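\documentclass[12pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{prop}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{remark}[theorem]{Remark}
  \newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Conf}{\operatorname{Conf}}

\title{The topological classification of line arrangements is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove that no algorithm decides whether two complex line
arrangements have isomorphic fundamental groups, homotopy equivalent
complements, or the same embedded topological type.
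This holds already for pairs of supersolvable arrangements defined
over number fields and having the same intersection lattice.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A basic aim in the theory of hyperplane arrangements is to read the
topology of the complement from finitely many data.
The cohomology ring is determined by the intersection lattice \cite{OS}.
For a real arrangement, the chambers give a cell complex with the
homotopy type of the complement \cite{Sal}, and also a partition of the
complement into contractible semi-algebraic pieces \cite{IY}.
Such descriptions do not say when two arrangements have the same
topology. There are two natural candidates for a criterion.

\begin{example}
The intersection lattice is too coarse. Rybnikov \cite{Ryb} found
two line arrangements with the same lattice and non-isomorphic
fundamental groups.
\end{example}

\begin{example}
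The connected component in the realization space of the lattice
determines the topology \cite{Ran}, and semi-algebraic geometry
computes it. But it is too fine. The two MacLane arrangements lie in
different components, and complex conjugation exchanges them.
\end{example}

We shall show that there is no computable criterion at all.
From a counter machine and an initial configuration, we construct two
supersolvable line arrangements $\A^+$, $\A^-$ over a number field,
with the same intersection lattice, such that
\begin{itemize}
\item[(i)] if the orbit of the configuration is finite, then an ambient
isotopy of $\C\PP^2$ carries $\A^+$ to $\A^-$, and
\item[(ii)] if it is infinite, then the complements of $\A^+$ and
$\A^-$ have non-isomorphic fundamental groups.
\end{itemize}
Hence every equivalence relation between ambient isotopy and
isomorphism of fundamental groups is undecidable
(Theorem \ref{thm:main}). This includes diffeomorphism, homeomorphism
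and homotopy equivalence of complements.

Rybnikov's example has been followed by real pairs with different
embeddings \cite{ACCM}, Galois conjugate pairs with different groups
\cite{ACGM}, and pairs whose groups have different lower central
series quotients \cite{AGV} or profinite completions \cite{Suc}.
These works separate particular pairs by computing an invariant.
Our theorem says that no algorithm computing such invariants can
succeed on all pairs and also recognize the equivalent ones.
It is an analogue of Markov's theorem on closed $4$-manifolds
\cite{Mar}, and of the undecidability of Hurwitz equivalence for
arbitrary tuples of braids \cite{LT}. Its source is different, however.
Our complements are aspherical, and their groups are extensions of
free groups by free groups, with solvable word problem.
What is undecidable is whether two solutions of a system of equations
between cross-ratios are joined by a path which satisfies the
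equations up to homotopy.

\section{Preliminary}
\label{sec:prel}

An arrangement $\A$ is a finite set of lines in $\PP^2=\C\PP^2$.
We write $\M(\A)$ for its complement, and call the intersection points
of its lines \emph{vertices}.
For a general point $o\in\PP^2$, let $\A^o$ be the union of $\A$ and
the lines joining $o$ to the vertices of $\A$. It is supersolvable,
with modular point $o$.

The following is a case of Thom's first isotopy lemma
(\cite[I.1.5]{GM}; for lines see \cite{Ran}).

\begin{prop}
\label{prop:thom}
Let $S_1(\tau),\dots,S_n(\tau)$, $0\leq\tau\leq1$, be smooth families
of embedded $2$-spheres in $\PP^2$, any two meeting transversally in
one point. Suppose that the set of concurrent triples is independent
of $\tau$. Then a topological ambient isotopy, smooth on the
complements, carries $\bigcup S_i(0)$ to $\bigcup S_i(1)$.
\end{prop}

In this case we say that the two unions are \emph{isotopic}.
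In an irreducible algebraic family of arrangements, the members with
the general incidence relations form a connected Zariski open set,
so they are all isotopic. We often use that a path in a complex
manifold can be pushed off a proper analytic subset which does not
contain its end points.

Put $U=\C\setminus\{0,1\}$. The cross-ratio of an ordered quadruple
in $\PP^1$ is the number $\lambda\in U$ for which it is projectively
equivalent to $(0,1,\infty,\lambda)$.
A \emph{marked sphere} is $\PP^1$ with at least three labelled points.
An \emph{isomorphism} of marked spheres is an isotopy class of
homeomorphisms preserving the orientation and the labels.
Equivalently, it is an outer isomorphism between the fundamental groups
of the punctured spheres which preserves the conjugacy class of each
positive meridian \cite[Chapter 8]{FM}.
A path of marked spheres defines an isomorphism, called its
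\emph{transport}. For four marked points, transport identifies
isomorphisms with homotopy classes of paths in $U$ between the two
cross-ratios.

We need three further known results. For the first see \cite{LS}.

\begin{prop}
\label{prop:free}
A non-trivial finitely generated normal subgroup of a free group has
finite index. An automorphism of a free group of rank two which is
trivial on the abelianization is inner.
\end{prop}

\begin{prop}[{\cite[Lemma 1.5]{Nor}}]
\label{prop:nori}
Let $f:M\to U$ be a surjective morphism from a smooth connected
variety, with connected general fibre and reduced fibres.
Then $f_*:\pi_1(M)\to\pi_1(U)$ is onto, and its kernel is the image of
the fundamental group of a general fibre. In particular the kernel is
finitely generated.
\end{prop}

A \emph{two-counter machine} has a finite set of states $q$, and a
partially defined step map on configurations $(q,a,b)$, where
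$a,b\in\Z_{\geq0}$. A step changes the state and changes at most one
counter by $\pm1$, according to $q$ and to which counters are zero.
The machine is \emph{reversible} if the step map is injective.

\begin{prop}[\cite{Mor}]
\label{prop:morita}
No algorithm decides whether the forward orbit of a given configuration
of a given reversible two-counter machine is finite.
\end{prop}

Indeed, Morita proves that these machines simulate all counter
machines. If finiteness of the orbit were decidable, we could decide
halting by following the finite orbits.

\section{Power systems}
\label{sec:power}

This section translates a machine into equations of the form
$\lambda_w=\lambda_v^2$ and $\lambda_w=\lambda_v^3$.
We fix a prime $\ell\geq5$, which will be specified in
\S\ref{subsec:constr}.

\begin{definition}
A \emph{power system} is a finite quiver without loops or isolated
nodes, with a distinguished node $v_0$ and the following data.
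Each node $v$ carries a rational number $\theta_v$ whose denominator is
divisible by $\ell$. Each arrow $e:v\to w$ carries $p_e\in\{2,3\}$
such that $p_e\theta_v-\theta_w\in\Z$.

Put $\Omega_v=\theta_v+\Z$. We denote by $\Omega$ the graph on
$\bigsqcup_v\Omega_v$ which, for each arrow $e:v\to w$, joins every
$\xi\in\Omega_v$ to $p_e\xi\in\Omega_w$.
\end{definition}

\begin{lemma}
\label{lem:machine}
From a reversible machine and a configuration $c_0$ one can compute a
power system with the following property. Every component of $\Omega$
which meets $\Omega_{v_0}$ meets it in exactly one point, and is finite
if and only if the orbit of $c_0$ is finite.
\end{lemma}

\begin{proof}
Let $c_0=(q_0,a_0,b_0)$. Delete the step ending at $c_0$, if there is
one. By injectivity, the component of $c_0$ in the graph of steps is
now a simple path starting at $c_0$, whose vertices form the orbit.

Let the machine act on pairs $(q,n)$, where $n$ is an integer prime to
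$\ell$. The counters are the exponents of $2$ and $3$ in $n$, and the
other factor of $n$ is left unchanged. Put $k=\max(a_0,b_0)+2$ and
$N=6^k$. For each state $q$ and each class $r$ modulo $N\ell$, prime to
$\ell$, the step is either undefined on the whole class or has the form
$$
(q,n)\longmapsto(q',\mu n),\qquad
\mu\in\{1,2,3,1/2,1/3\}.
$$

Take a node $(q,\rho)$ with $\theta=\rho/\ell$ for each state $q$ and
each $\rho\in(\Z/\ell)^\times$. Identify the pair $(q,n)$ with the
point $n/\ell$ of $\Omega_{(q,n\bmod\ell)}$.
For each $(q,r)$ on which the step is defined, take a node with
$\theta=r/(N\ell)$. Join it to $(q,r)$ and to $(q',\mu r)$ by two
chains of arrows through new nodes, the products of the $p_e$ along
the chains being $N$ and $N\mu$.
Finally put $n_0=2^{a_0}3^{b_0}$ and $\theta_{v_0}=n_0/(N\ell)$, and join
$v_0$ to $(q_0,n_0)$ by one such chain with product $N$.
Discard isolated nodes.

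Each chain attaches to every point of its last set $\Omega_w$ one
finite path, possibly of length zero. This path reaches the first node
of the chain exactly when $n$ lies in the given class modulo $N\ell$.
Thus $\Omega$ is obtained from the graph of steps by subdividing edges
and attaching finitely many finite paths at each vertex.
The points of $\Omega_{v_0}$ are attached to the pairs $(q_0,n)$ with
$n\equiv n_0$ modulo $N\ell$, and all these pairs represent $c_0$.
\end{proof}

From now on we fix this power system.
Put $\lambda_v=e^{2\pi i\theta_v}$ and $u_e(s)=s^{p_e}$.
Add one node $*$ and one arrow $e_*:*\to v_0$, with $p_{e_*}=2$ and
$u_{e_*}(s)=1-s^2$. The equations
$$
\lambda_w=u_e(\lambda_v)\qquad(e:v\to w)
$$
have two solutions $\lambda^\pm$ in $U$ which extend $(\lambda_v)$.
They are given by $\lambda^\pm_*=\pm\eta$, where
$\eta^2=1-\lambda_{v_0}$.
Let $U_p=\{s\in\C\mid s\neq0,\ s^p\neq1\}$. Then $U_{p_e}\subset U$,
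and $u_e$ maps $U_{p_e}$ to $U$.

\begin{definition}
\label{def:linked}
Two solutions $\lambda,\lambda'$ are \emph{linked} if there are paths
$\delta_v$ in $U$ from $\lambda_v$ to $\lambda'_v$, and for each arrow
$e:v\to w$ a path $\gamma_e$ in $U_{p_e}$, such that
$$
\gamma_e\simeq\delta_v\quad\mbox{and}\quad
u_e\circ\gamma_e\simeq\delta_w
$$
in $U$, relative to the end points.
\end{definition}

\begin{prop}
\label{prop:linked}
\begin{itemize}
\item[$(1)$] If the orbit of $c_0$ is finite, then $\lambda^+$ and
$\lambda^-$ are linked.
\item[$(2)$] If it is infinite, then $\lambda^+$ is linked neither to
$\lambda^-$ nor to the complex conjugate of $\lambda^-$.
\end{itemize}
\end{prop}

\begin{proof}
For $v\neq *$, the map $E_v(\zeta)=\lambda_ve^{-2\pi i\zeta}$ is a
covering $\C\setminus\Omega_v\to U$ with $E_v(0)=\lambda_v$.
For an arrow $e:v\to w$ other than $e_*$ we have
$$
E_v(\zeta)^{p_e}=E_w(p_e\zeta),\qquad
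E_v^{-1}(U_{p_e})=\C\setminus p_e^{-1}\Omega_w,\qquad
\Omega_v\subset p_e^{-1}\Omega_w .
$$

(1) Let $C$ be a finite component of $\Omega$ meeting $\Omega_{v_0}$.
For real $\xi\neq0$, let $y_\xi$ be the loop which goes from $0$ to $\xi$
through the upper half-plane, circles $\xi$ once, and returns.
Let $\delta_v$ be the image under $E_v$ of the product of the $y_\xi$,
$\xi\in C\cap\Omega_v$, in increasing order of $\xi$.
Let $\gamma_e$ be the image under $E_v$ of the product of the
$y_{\xi/p_e}$, $\xi\in C\cap\Omega_w$, in increasing order.
Then $u_e\circ\gamma_e\simeq\delta_w$.
In $U$, the factors with $\xi/p_e\notin\Omega_v$ become trivial.
As $C$ is a component, the other factors are exactly those of
$\delta_v$, in the same order. Hence $\gamma_e\simeq\delta_v$.

The loop $\delta_{v_0}$ winds once around $1$. So $1-\delta_{v_0}$ has a
square root which is a path in $U_2$ from $\eta$ to $-\eta$.
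Take this path as $\gamma_{e_*}$ and $\delta_*$.

(2) Suppose that such paths exist. Let $2\pi n_v$ be the change of the
argument along $\delta_v$. Then $n_w=p_en_v$ for every arrow other than
$e_*$. An infinite component of $\Omega$ meeting $\Omega_{v_0}$ contains
two different points of the same $\Omega_v$. A path between them gives a
closed walk in the quiver along which the product of the $p_e^{\pm1}$
is not $1$. Therefore $n_v=0$ on the connected component of $v_0$ in the
power system. This excludes the complex conjugate, for which
$n_{v_0}\equiv-2\theta_{v_0}$ modulo $\Z$.

In the case of $\lambda^-$, it follows that on this component the
$\delta_v$ and $\gamma_e$ lift to loops based at $0$.
For $\xi\in\Omega_v$, let $W(\xi)$ be the winding number around $\xi$ of
the lift of $\delta_v$. The lift of $\gamma_e$ shows that $W$ takes the
same value at $\xi\in\Omega_v$ and $p_e\xi\in\Omega_w$.
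So $W$ is constant on components of $\Omega$. It has finite support,
hence vanishes on $\Omega_{v_0}$. Thus $\delta_{v_0}$ has winding
number zero around $1$. But $1-\delta_{v_0}$ is homotopic to the square
of a path from $\eta$ to $-\eta$, so this winding number is odd.
\end{proof}

\section{The arrangements}
\label{sec:arr}

In \S\ref{subsec:nets} we realize the maps $s\mapsto s^2$ and
$s\mapsto s^3$ by lines, in a way which can be recognized up to
homotopy. In \S\ref{subsec:constr} we assemble these pieces according
to the quiver.

\subsection{Two nets}
\label{subsec:nets}

Let $(X:Y:Z)$ be coordinates on $\PP^2$ and $\omega=e^{2\pi i/3}$.
For $p=2,3$ we define a rational function $f$ of degree $p$, a line $L$
and a number $s$, depending on a parameter $t$.

\medskip
\noindent
\emph{Case $p=2$.} For $t\neq0,\pm1$, put
$$
f=\frac{Z^2-X^2}{(tX+Y)^2-X^2},\qquad
L=\{Y=0\},\qquad s=\frac{t-1}{t+1}.
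$$
The fibres of $f$ over $0,1,\infty$ are pairs of lines.
In the coordinate $z=Z/X$ on $L$, we have $f|_L=(z^2-1)/(t^2-1)$.
The quadruples
\begin{equation}
\label{eq:quad2}
(1,\infty,-1,t)\quad\mbox{and}\quad(1,-t,-1,t)
\end{equation}
have cross-ratios $s$ and $s^2$.

\medskip
\noindent
\emph{Case $p=3$.} For $t\neq0$, $t^6\neq1$, put
$$
f=\frac{Z^3-3XYZ-X^3-Y^3}{(t^3-1)(X^3-t^{-3}Y^3)},\qquad
L=\{X=Y\},\qquad s=\frac{t-\omega}{\omega(t-\omega^2)}.
$$
The fibre over $\infty$ consists of three concurrent lines.
The fibres over $0$ and $1$ are the triangles
$$
\prod_{k=0}^2(Z-\omega^kX-\omega^{-k}Y)=0,\qquad
\prod_{k=0}^2(Z-t\omega^kX-t^{-1}\omega^{-k}Y)=0 .
$$
In the coordinate $z=Z/X$, we have
$f|_L=(z+1)^2(z-2)/(t^3+t^{-3}-2)$. It takes the value $1$ at the points
$z_k=t\omega^k+t^{-1}\omega^{-k}$. Factoring $z_k+1$ and $z_k-2$ gives
$(z_1+1)/(z_2+1)=s$ and $(z_2-2)/(z_1-2)=s^2$. Hence the quadruples
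\begin{equation}
\label{eq:quad3}
(-1,z_2,\infty,z_1)\quad\mbox{and}\quad(-1,z_2,2,z_1)
\end{equation}
have cross-ratios $s$ and $s^3$.

\medskip
In both cases we use $s$ as the parameter. It runs over a cofinite
subset $H_p$ of $U_p$. We call the $3p$ lines over $0,1,\infty$ the
\emph{net}. We write $g_s=f|_L$, and let $B_s$ be the marked sphere
$L$ with the labelled points of $g_s^{-1}\{0,1,\infty\}$.

The polynomial $g_s$ has exactly one critical point outside the marked
points. Every polynomial of degree $p$ with the same multiplicities
over $0$ and $1$, and with labelled preimages, equals $g_s$ for a unique
$s\in H_p$ after an affine change of $z$.
For $p=3$ this is Cardano's formula. In particular the complex
conjugate of $(B_s,g_s)$ is $(B_{\bar s},g_{\bar s})$.

\begin{lemma}
\label{lem:net}
The pencil defined by $f$ has reduced members and a smooth general
member. Only the members over $0,1,\infty$ are unions of lines.
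\end{lemma}

\begin{proof}
There are $p^2$ distinct base points. For $p=3$, the vertices of the
first triangle lie on $Y^3=X^3$ and those of the second on
$Y^3=t^6X^3$, whereas the triangles meet on $Y^3=t^3X^3$.
So all members are smooth at the base points, and the first assertion
follows. A pencil of conics with four base points has three singular
members. For $p=3$, the Euler characteristics of the singular members
are positive and add up to $12$. The net contributes $4+3+3$, and a
further union of three lines would contribute at least $3$.
\end{proof}

\begin{lemma}
\label{lem:hurwitz}
Let $h:B_s\to B_{s'}$ be an isomorphism of marked spheres. Suppose that
$g_{s'}\circ h$ and $g_s$ are homotopic as maps from the punctured
sphere to $U$. Then $h$ is the transport along a path in $H_p$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the disc obtained by cutting $\C$ along the two rays
$(-\infty,0]$ and $[1,\infty)$. After moving $s$ and $s'$ slightly, we
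may assume that $g_s$ and $g_{s'}$ are transverse to the open rays.
Call a smooth map $g$ from the punctured sphere $B_s$ to $U$
\emph{tame} if, near each puncture, it is an orientation preserving
covering onto the same cusp and of the same degree as $g_s$.

Let $g$ be tame and transverse to the rays. The preimage of the rays
consists of arcs and circles. By the co-orientation, each arc runs from
a finite marked point to $\infty$. Every finite marked point is the end
of an arc. Hence each circle bounds a disc containing no arcs and no
marked points. We call the isotopy class of the system of arcs the
\emph{pattern} of $g$.

The arcs cut the sphere into discs, and the boundary of each disc
covers $\partial\Delta$. Extend these coverings to branched coverings of
$\Delta$. We obtain a branched covering of the sphere of degree $p$.
By the Riemann--Hurwitz formula, one disc has degree two and any other
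has degree one. This branched covering has the form $g_{s''}\circ k$,
with $s''\in H_p$ and an isomorphism $k:B_s\to B_{s''}$.
The pair $(s'',k)$ depends only on the pattern and on the position of
the free critical value in $\Delta$. So the pattern determines
$(s'',k)$ up to transport along paths in $H_p$.
The maps $g_s$ and $g_{s'}\circ h$ give $(s,\mathrm{id})$ and $(s',h)$.

These two maps are homotopic through tame maps. Indeed, the centralizer
of a non-trivial peripheral element of $\pi_1(U)$ is its cusp group, so
near each puncture the homotopy can be deformed into the cusp.
Along a generic such homotopy, the preimage of the rays changes by
isotopies, births and deaths of circles, and saddle moves.
A move which involves, creates or removes a circle does not change the
pattern. Any other saddle move takes place along a band in one of the
discs, joining two different sides which cover the same side of
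$\Delta$. This disc is the one of degree two, and the band is unique up
to isotopy once the side of $\Delta$ is given.
Exactly the same move occurs when the free critical value crosses that
side of $\Delta$, which happens along a path in $H_p$.
Thus $(s,\mathrm{id})$ and $(s',h)$ are related by transport.
\end{proof}

\subsection{Construction}
\label{subsec:constr}

Fix affine coordinates $(x,y)$, and identify the points of the line at
infinity $L_\infty$ with slopes. For each node $v$, including $*$,
choose $m_v\in\PGL_2(\C)$. For $\lambda\in U$, put
$$
Q_v(\lambda)=m_v(0,1,\infty,\lambda),
$$
a quadruple in $L_\infty$ with cross-ratio $\lambda$.

Suppose that a line $L\neq L_\infty$ contains a quadruple with the same
cross-ratio as a given quadruple in $L_\infty$.
Let $z\mapsto z'$ be the projectivity $L\to L_\infty$ between them.
Choose a general point $a\in L$ and general points $q,q'$ on the line
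$aa'$. The correspondence $qz\mapsto q'z'$ between the pencils at $q$
and $q'$ fixes their common line. It is therefore a perspectivity, that
is, the points $qz\cap q'z'$ lie on a line $D$.
The \emph{bridge} between the two quadruples consists of $D$ and the
eight lines $qz$, $q'z'$, where $z$ runs over the quadruple in $L$.

\begin{definition}
Let $e:v\to w$ be an arrow and $s\in H_{p_e}$.
A \emph{block} of type $(e,s)$ consists of the following lines.
\begin{itemize}
\item[(a)] The image of the net and of $L$ under a projective
transformation.
\item[(b)] The lines joining a point $q_0$ to the marked points of
$B_s$.
\item[(c)] Bridges from the two quadruples in \eqref{eq:quad2} or
\eqref{eq:quad3} to $Q_v(s)$ and $Q_w(u_e(s))$, respectively.
For $e=e_*$, the first two points of the second quadruple are
exchanged, so that its cross-ratio is $1-s^2$.
\item[(d)] For each line in (a)--(c), two points on it, called
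\emph{tags}, and some further lines through each tag, called
\emph{tag lines}.
\end{itemize}
\end{definition}

The numbers of tag lines through the various tags of all blocks are
chosen pairwise distinct, and larger than the total number of the other
lines, including $L_\infty$. The eight slopes in $Q_v(s)$ and
$Q_w(u_e(s))$ are called the \emph{ports} of the block.

The lines of a block depend rationally on a point of
$H_{p_e}\times\PGL_2(\C)^2\times\mathbb{A}_e$. Here $\PGL_2(\C)^2$
records $m_v,m_w$, and the affine space $\mathbb{A}_e$ records the other
choices. Let $R_e$ be the Zariski open subset on which no line is
vertical and the block, together with $L_\infty$, has its general
incidence relations. The image of $R_e$ in the $s$-line omits only
finitely many values. They depend only on the function $u_e$, since
general tag lines can always be added.
We now fix the prime $\ell$ so large that, for every root of unity
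$\lambda$ of order divisible by $\ell$, none of $\lambda$,
$\pm\sqrt{1-\lambda}$ is omitted. It does not depend on the machine.

\begin{definition}
Let $\A^\pm_0$ consist of $L_\infty$ and one block of type
$(e,\lambda^\pm_v)$ for each arrow $e:v\to w$, all choices being
general. Put $\A^\pm=(\A^\pm_0)^o$.
\end{definition}

\begin{lemma}
\label{lem:lattice}
The arrangements $\A^+$ and $\A^-$ have the same intersection lattice.
They can be computed, with coefficients in a number field.
\end{lemma}

\begin{proof}
By the choice of $\ell$, the parameters of each block lie in $R_e$.
Fix $s,m_v,m_w$. We claim that every slope of the block other than a
port still varies. This is clear except for the line $D$ of a bridge.
For general choices, the projectivity $z\mapsto z'$ is not a
perspectivity, so we may take $q$ to be the point $aa'\cap zz'$ for a
general $z\in L$. Then $D$ passes through $z'$, which proves the claim.
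Hence lines of different blocks are parallel only at common ports.
The blocks can be translated independently, so all other intersections
between different blocks are double points. This determines the lattice
of $\A^\pm_0$, and so that of $\A^\pm$.

The general incidence relations are found by computing with
indeterminate parameters. One then searches for rational values of the
parameters which have the same relations.
\end{proof}

\section{Isotopies}
\label{sec:isotopy}

We shall move the blocks separately, and repair the mismatch of their
slopes by bending the lines.

\begin{prop}
\label{prop:isotopy}
If $\lambda^+$ and $\lambda^-$ are linked, then $\A^+$ and $\A^-$ are
isotopic.
\end{prop}

\begin{proof}
All paths below are smooth and are parametrized by $\tau\in[0,1]$.
We write $\Conf_n$ for the space of $n$ distinct labelled points in
$\C$.

\emph{Step 1: the slopes.}
Let $\delta_v,\gamma_e$ be as in Definition \ref{def:linked}.
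We may assume that $\gamma_e$ lies in $H_{p_e}$. Let $K\subset U$ be a
compact neighbourhood of these paths and of the homotopies between
them. Choose general $m_v$ which map $K\cup\{0,1,\infty\}$ into
pairwise disjoint discs in $\C$. As general members of a family are
isotopic, we may use these $m_v$ for both arrangements.

Join the parameters of the two blocks belonging to $e:v\to w$ by a path
whose first coordinate is $\gamma_e$ and along which $m_v,m_w$ are
constant. Perturb it to a path $r_e(\tau)$ in $R_e$.
The distinct slopes of the block $r_e(\tau)$ form a path
$\sigma_e(\tau)$ in some $\Conf_n$. Its ports form a path in $\Conf_8$
which is homotopic to
\begin{equation}
\label{eq:ports}
\bigl(Q_v(\delta_v(\tau)),\ Q_w(\delta_w(\tau))\bigr).
\end{equation}
The map $\Conf_n\to\Conf_8$ is a fibration. So $\sigma_e$ is homotopic,
relative to its end points, to a path $d_e$ whose ports are exactly
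\eqref{eq:ports}. Perturb the other slopes of the $d_e$ so that slopes
of different blocks never coincide, except at common ports.
Let $\rho_e(\tau,\kappa)$, $0\leq\kappa\leq1$, be the resulting homotopy
from $\sigma_e$ to $d_e$. It is independent of $\kappa$ for $\tau=0,1$.

\emph{Step 2: bending.}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,R]$ and to
$1$ on $[2R,\infty)$. Choose a centre
$(x_e(\tau),y_e(\tau))\in\C^2$ for each arrow.
Replace a line $y=mx+b$ of the block $r_e(\tau)$ by the graph of
\begin{equation}
\label{eq:bent}
y=y_e+\rho\bigl(\tau,\chi(|x-x_e|)\bigr)\,(x-x_e)+b,
\end{equation}
where $\rho$ is the coordinate of $\rho_e$ belonging to the slope $m$.
Its closure in $\PP^2$ is a smooth sphere. Over $|x-x_e|\leq R$ it is a
translate of the given line. Over $|x-x_e|\geq2R$ it is a line whose
slope is the corresponding entry of $d_e(\tau)$.

Take $R$ large, uniformly in $\tau$. Then two graphs of the same block
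do not meet over $|x-x_e|\geq R$. Indeed, their values of $\rho$ either
stay a definite distance apart, or are equal while their constants $b$
differ. So the graphs of one block have the same intersections as its
lines.

Choose the paths of centres so that the $x_e(\tau)$ are distinct, and
so that no line through the centre of $e$ with slope in $d_e(\tau)$
contains another centre. Then multiply all centres by a large constant.
Over $|x-x_e|\leq2R$, the graphs of the block $e$ stay within bounded
distance of their centre, and all other graphs are straight and far from
it. Thus two spheres from different blocks meet once, at a point where
both are straight. After a small perturbation of the centres, three
graphs from three different blocks are never concurrent in $\C^2$.
By Step 1, the incidences on $L_\infty$ do not depend on $\tau$.

Together with $L_\infty$, we have obtained a family as in Proposition
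\ref{prop:thom}. For $\tau=0,1$ nothing is bent, and we have general
members of the families defining $\A_0^+$ and $\A_0^-$.

\emph{Step 3: the lines through $o$.}
The spheres \eqref{eq:bent} avoid the point $o_\infty$ at infinity of
the $y$-axis, and meet every line through $o_\infty$ transversally once.
By compactness the same holds for all points $o$ near $o_\infty$.
Choose a path $o(\tau)$ near $o_\infty$ which avoids $L_\infty$ and all
lines joining two vertices at time $\tau$. This is possible because the
set to be avoided has real codimension two. Add the lines joining
$o(\tau)$ to the vertices, and apply Proposition \ref{prop:thom}.
\end{proof}

\section{Fundamental groups}
\label{sec:group}

It remains to recover the paths $\delta_v$ and $\gamma_e$ from an
abstract isomorphism of groups. We omit the signs $\pm$ in statements
which apply to both arrangements.

Let $n=|\A_0|$ and $G=\pi_1(\M(\A))$. Projection from $o$ makes
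$\M(\A)$ a fibre bundle over a punctured sphere $B$, whose punctures
correspond to the vertices of $\A_0$. Hence there is an exact sequence
$$
1\longrightarrow F\longrightarrow G\longrightarrow\pi_1(B)
\longrightarrow1 .
$$
Here $F$ is the group of a sphere with $n+1$ punctures, which are
labelled by the set $\A_0\cup\{o\}$. Let $t_i\in F$ denote their
meridians. For a vertex $P$ of $\A_0$, let $I_P$ be the set of lines of
$\A_0$ through $P$. The monodromy around the corresponding puncture of
$B$ is the Dehn twist about a curve $c_P$ which separates $I_P$ from
the other punctures.

From now on, suppose that $\Phi:G^+\to G^-$ is an isomorphism.

\begin{lemma}
\label{lem:meridian}
We have $\Phi(F^+)=F^-$. After replacing $\A^-$ by its complex
conjugate if necessary, $\Phi$ permutes the conjugacy classes of the
$t_i$, and fixes all labels except possibly those of tag lines.
\end{lemma}

\begin{proof}
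The tag lines produce more than $n+1$ vertices. So the rank of
$\pi_1(B)$, and of each of its subgroups of finite index, exceeds the
rank $n$ of $F$. By Proposition \ref{prop:free}, the image of
$\Phi(F^+)$ in $\pi_1(B^-)$ is trivial. The same applies to
$\Phi^{-1}$, so $\Phi(F^+)=F^-$.

We claim that a conjugacy class of $F$ which is invariant under $G$ is
peripheral. Such a class is fixed by the twist about each $c_P$, so its
geometric intersection number with $c_P$ is zero. If it is not
peripheral, the curves $c_P$ do not fill the fibre. Then some essential
simple closed curve is disjoint from all of them up to isotopy.
Let $I$ be the set of punctures on the side not containing $o$, so that
$2\leq|I|\leq n-1$. Take lines $\Lambda\in I$ and
$\Lambda'\notin I$, and let $P=\Lambda\cap\Lambda'$.
The set $I_P$ meets $I$ and is not contained in it. As the two curves
are disjoint, $I\subset I_P$. Hence every $\Lambda'\notin I$ passes
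through a common point of the lines in $I$. But $\A_0$ is not a pencil.
This proves the claim.

The invariant classes which are not proper powers are thus those of the
$t_i^{\pm1}$. So $\Phi(t_i)$ is conjugate to
$t_{\pi(i)}^{\varepsilon_i}$ for some permutation $\pi$ and signs
$\varepsilon_i$. The only relation in $H_1(F)$ is $\sum t_i=0$, so all
signs are equal. Complex conjugation reverses them. We may therefore
assume that they are positive.

Call a set $J$ of four punctures \emph{rigid} if $G$ acts by inner
automorphisms on the quotient of $F$ obtained by filling all other
punctures. The permutation $\pi$ preserves rigidity.
If the lines in $J$ are concurrent, the cross-ratio of the four
punctures is constant over $B$, and $J$ is rigid.
Otherwise exactly two of the lines in $J$ pass through some vertex $P$.
The twist about $c_P$ then acts non-trivially, and $J$ is not rigid.
It follows that $\pi$ permutes the sets $I_P\cup\{o\}$ with
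$|I_P|\geq3$. It preserves each one belonging to a tag, because of its
size. Two such sets for tags on different lines meet only in $o$.
The two tags on one line give sets meeting in $o$ and that line.
Finally, $L_\infty$ is the only line containing no tag.
So $\pi$ fixes $o$ and all lines other than tag lines.
\end{proof}

The complex conjugate of $\A^-$ is built from nets, pencils and bridges
in the same way as $\A^-$, with conjugate cross-ratios. Only this
structure is used below, so we keep the notation $\A^-$ in both cases.

We consider two kinds of maps $\varphi:\M(\A)\to T$ to punctured
spheres. The first is the projection from one of the points $q_0,q,q'$
of a block. Here $T$ is the pencil at this point with the lines of
(b), or the four lines of the bridge, removed. The second is the map
$f$ of a net, with $T=U$.

\begin{lemma}
\label{lem:pencil}
For each such $\varphi$ there is an isomorphism of marked spheres
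$h_\varphi:T^+\to T^-$ with
$\varphi^-_*\circ\Phi=(h_\varphi)_*\circ\varphi^+_*$ up to conjugation.
For a net, $h_\varphi$ is the identity of $U$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a projection. The map $F\to\pi_1(T)$ is obtained by
filling all punctures outside the pencil. By Lemma \ref{lem:meridian},
$\Phi$ induces an isomorphism $\pi_1(T^+)\to\pi_1(T^-)$ preserving the
classes of meridians. This is $h_\varphi$, and the formula holds on
$F^+$. The normal subgroup $F^+$ maps onto the group $\pi_1(T^-)$,
which has trivial centre. So a homomorphism $G^+\to\pi_1(T^-)$ with this
restriction is unique, and the formula holds on $G^+$.

Let $\varphi=f$, and put $f_1=f^+_*$, $f_2=f^-_*\circ\Phi$.
Write $\bar f_1,\bar f_2$ for the induced maps to $H_1(U)=\Z^2$.
They agree on $F^+$ by Lemma \ref{lem:meridian}, and map it onto
$\Z^2$. For $g\in G^+$ and $t\in F^+$, the commutator $[g,t]$ lies in
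$[F^+,F^+]$. Hence its images under $f_1$ and $f_2$ agree in the second
lower central quotient $\bigwedge^2\Z^2$ of $\pi_1(U)$. This says that
$$
\bar f_1(g)\wedge\bar f_1(t)=\bar f_2(g)\wedge\bar f_1(t)
$$
for all $t$. So $\bar f_1=\bar f_2$ on $G^+$.

By Lemma \ref{lem:net} and Proposition \ref{prop:nori}, both $f_1$ and
$f_2$ are onto and have finitely generated kernels.
Thus $f_2(\ker f_1)$ is a finitely generated normal subgroup of
$\pi_1(U)$ contained in the commutator subgroup. It is trivial by
Proposition \ref{prop:free}, and so is $f_1(\ker f_2)$.
Therefore $f_1$ and $f_2$ differ by an automorphism of $\pi_1(U)$ which
is trivial on homology. This automorphism is inner.
\end{proof}

\begin{lemma}
\label{lem:tie}
Let $\Lambda\in\A_0$ be a line other than a tag line.
Let $\varphi:\M(\A)\to T$ be a projection and $\varphi':\M(\A)\to T'$ a
map of either kind, both non-constant on $\Lambda$.
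Identify $T$ with an open subset of $\Lambda$ by $\varphi$, and suppose
that $\varphi'|_\Lambda$ defines a map $\psi:T\to T'$. Then
$$
\psi^-\circ h_\varphi\simeq h_{\varphi'}\circ\psi^+ .
$$
\end{lemma}

\begin{proof}
The centralizer of $t_\Lambda$ in $F$ is $\langle t_\Lambda\rangle$.
The boundary of a tubular neighbourhood of $\Lambda$, taken over $B$,
gives a subgroup of $G$ which centralizes $t_\Lambda$, contains it, and
maps onto $\pi_1(B)$. So this subgroup is the whole centralizer of
$t_\Lambda$ in $G$. Its image in $\pi_1(T)\times\pi_1(T')$ is the graph
of $\psi_*$, up to conjugation.
By Lemma \ref{lem:meridian}, $\Phi$ carries this centralizer in $G^+$ to
a conjugate of the one in $G^-$. By Lemma \ref{lem:pencil}, the two
composites therefore induce conjugate homomorphisms.
As $T'$ is aspherical, they are homotopic.
\end{proof}

\begin{prop}
\label{prop:group}
If $G^+\cong G^-$, then $\lambda^+$ is linked to $\lambda^-$ or to its
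complex conjugate.
\end{prop}

\begin{proof}
Consider the block of an arrow $e:v\to w$.
The projection from $q_0$ identifies its pencil with $B_s$, so Lemma
\ref{lem:pencil} gives an isomorphism $h:B_{s^+}\to B_{s^-}$.
Apply Lemma \ref{lem:tie} to the line $L$, this projection and the net.
We get $g_{s^-}\circ h\simeq g_{s^+}$.
By Lemma \ref{lem:hurwitz}, $h$ is the transport along a path
$\gamma_e$ in $H_{p_e}\subset U_{p_e}$. On the two quadruples in $L$, it
induces the isomorphisms given by the paths $\gamma_e$ and
$u_e\circ\gamma_e$ in $U$.

Now take a bridge of this block. Apply Lemma \ref{lem:tie} to $L$ and
the projections from $q_0$ and $q$, and then to $D$ and the projections
from $q$ and $q'$. It follows that the isomorphism of the pencil at
$q'$ is given by $\gamma_e$ for the bridge to $Q_v$, and by
$u_e\circ\gamma_e$ for the bridge to $Q_w$.

Finally, any two bridges ending at the same node $v$ have pencils
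which meet $L_\infty$ in the same quadruple $Q_v$.
Lemma \ref{lem:tie}, applied to $L_\infty$, shows that they give the
same homotopy class of paths in $U$. Call it $\delta_v$.
These paths satisfy Definition \ref{def:linked}.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
There is an algorithm which takes a reversible two-counter machine and
a configuration $c_0$, and produces two supersolvable line arrangements
$\A^+,\A^-$ over a number field, with the same intersection lattice,
such that the following hold.
\begin{itemize}
\item[$(1)$] If the orbit of $c_0$ is finite, then $\A^+$ and $\A^-$ are
isotopic in $\PP^2$ and their complements are diffeomorphic.
\item[$(2)$] If the orbit of $c_0$ is infinite, then
$\pi_1(\M(\A^+))\not\cong\pi_1(\M(\A^-))$.
\end{itemize}
Consequently, for pairs of such arrangements, no algorithm decides any
of the following: ambient isotopy; homeomorphism of the embedded
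unions of lines; diffeomorphism, homeomorphism or homotopy equivalence
of the complements; isomorphism of the fundamental groups.
\end{theorem}

\begin{proof}
The arrangements are given by Lemmas \ref{lem:machine} and
\ref{lem:lattice}. Assertion (1) follows from Propositions
\ref{prop:linked} (1) and \ref{prop:isotopy}. Assertion (2) follows from
Propositions \ref{prop:linked} (2) and \ref{prop:group}.
Each of the listed relations holds in case (1) and fails in case (2).
So it is undecidable by Proposition \ref{prop:morita}.
\end{proof}

\begin{remark}
The arrangements above have non-real cross-ratios. We do not know
whether the theorem holds for complexified real arrangements.
\end{remark}

\begin{remark}
Several ingredients are classical. Storing counters in prime exponents
is due to Minsky, and the use of residue classes goes back to Conway
\cite{Con}. Definition \ref{def:linked} is a form of Nielsen
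equivalence. Imposing equations by perspectivities is von Staudt's
method, which underlies Mn\"ev's universality theorem \cite{Mne}.
For nets and their pencils see \cite{FY}. Recognizing a fibration by a
finitely generated normal subgroup is an argument of Catanese
\cite{Cat}. The bending in \S\ref{sec:isotopy} is similar in spirit to
the braiding of plane curves in \cite{ADK}.
\end{remark}

\end{document}
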